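\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}

\newtheorem{statement}{}
\newtheorem{theorem}[statement]{Theorem}
\newtheorem{lemma}[statement]{Lemma}
\newtheorem{proposition}[statement]{Proposition}
\newtheorem{definition}[statement]{Definition}
\newtheorem{corollary}[statement]{Corollary}

\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\renewcommand\P{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\ind{\mathbf 1}

\title{A non-reflexive Grothendieck space whose dual is a Grothendieck space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\bf Abstract.} \emph{We construct a non-reflexive Banach space $X$ such that $X$, $X^\ast$ and
all the higher duals of $X$ are Grothendieck spaces. All these spaces have finite cotype; in particular, a
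non-reflexive dual Grothendieck space need not contain $c_0$.}
\bigskip

\section{Introduction and Notation.}

In 1953, A. Grothendieck proved that every weak$^\ast$ convergent sequence in the dual of $\ell_\infty$ is
weakly convergent (\cite{Gro}). The Banach spaces sharing this property with $\ell_\infty$ are now called
\emph{Grothendieck spaces}. Reflexive spaces are trivial examples. J. Bourgain showed that $H^\infty$ is a
Grothendieck space (\cite{Bo1}), H. Pfitzner did so for von Neumann algebras (\cite{Pf}), and recently H. Li,
S. Luo, L. Wu and D. Zhou did so for $\ell_\infty(E)$, with $E$ super-reflexive (\cite{LLWZ}).
\smallskip

None of the classical non-reflexive examples has a Grothendieck dual. This leads to the following question,
which belongs to the circle of problems raised by J. Diestel in 1973 (\cite{Di}) and surveyed by
M. Gonz\'alez and T. Kania (\cite{GK}):
\begin{center}
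\emph{If both $X$ and $X^\ast$ are Grothendieck spaces, must $X$ be reflexive?}
\end{center}
A counterexample has to avoid $c_0$ on both sides. Indeed, if $X$ contains $c_0$, then $\ell_1$ is a quotient
of $X^\ast$; and if $X^\ast$ contains $c_0$, then $\ell_1$ is a quotient of $X$, by a theorem of Bessaga and
Pe{\l}czy\'nski. The answer is therefore positive as soon as $X$ or $X^\ast$ has Pe{\l}czy\'nski's property
$(V)$, which says that every non-weakly compact operator on the space fixes a copy of $c_0$. Now all the spaces
listed above have $(V)$, as does R. Haydon's Grothendieck space $C(K)$ not containing $\ell_\infty$
(\cite{Ha}). On the relation between the two properties, see \cite{GK}, Problem~4, and \cite{Pa}.
\smallskip

We show here that the answer is negative, and that one may even require all the iterated duals of $X$ to be
Grothendieck spaces (Theorem~\ref{main} and Corollary~\ref{duals}).
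\smallskip

Our starting point is the argument by which P. Lef\`evre, D. Li, H. Queff\'elec and L. Rodr{\'\i}guez-Piazza
obtained their criterion of weak compactness on subspaces of Morse-Transue spaces (\cite{LLQR}, Lemma~7). They
cut functions which are small in measure down to humps, and prove that the sum of the moduli of these humps
still belongs to the Orlicz space. We carry out this scheme in other function lattices, and keep track of the
norm of the sum (Lemma~\ref{humps}). The humps span a copy of $c_0$, which is precisely what we must avoid.
However, the numerical estimate that they yield survives a small perturbation of the lattice, whereas the
copies of $c_0$ need not. Our space $X^\ast$ is such a perturbation, and it is chosen so that $X$ has an
extension property which makes it a Grothendieck space too.

Several other ingredients are borrowed. The way of adding extensions of operators to a space is due to
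S. V. Kislyakov (\cite{Ki}), and its iteration with a small parameter to G. Pisier and to J. Bourgain and
G. Pisier (\cite{Pi, BP}); Pisier's space, which has cotype $2$ together with its dual, is the closest
relative of ours. Quantitative forms of the Grothendieck property were introduced by H. Bendov\'a (\cite{Be}),
and the stability of Banach space properties under small perturbations of a subspace is a classical theme
(see~\cite{Os}). Controlling a gliding hump by a weak$^\ast$ limit of measures is a device
from~\cite{Bo2}; uniformly convex fibres are used, in another way, in~\cite{LLWZ}; and vectors indexed by the
branches of a tree, as an obstruction to extending operators into $c_0$, are modelled on~\cite{JL}.
\medskip

All spaces are real, $\N=\{1,2,\ldots\}$, and $B_Y$ is the closed unit ball of $Y$. We write
$\ell_\infty(I;Y)$ and $\ell_1(I;Y)$ for the $\ell_\infty$-sum and the $\ell_1$-sum of copies of $Y$ indexed by
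a set $I$. Quotients of Grothendieck spaces are Grothendieck spaces, and $\ell_1$ is not one.

If $Y$ is not a Grothendieck space, then:
\begin{equation}\label{normal}
\begin{array}{c}
\text{there are a weak$^\ast$ null sequence $(\phi_n)_n$ in $B_{Y^\ast}$ and $\xi\in B_{Y^{\ast\ast}}$}\\
\text{such that $\xi(\phi_n)\geq 3/4$ for every $n$.}
\end{array}\tag*{($\ast$)}
\end{equation}
To see this, take a weak$^\ast$ null sequence $(\psi_n)_n$ on which some element of $Y^{\ast\ast}$ is
$\geq 1$. The distances from $0$ to the sets $K_N={\rm conv}\,\{\psi_n\,;\ n\geq N\}$ increase to a finite
positive limit, which we make equal to $7/8$ by rescaling. Fix $N$ with ${\rm dist}\,(0,K_N)>3/4$, get $\xi$ by
separation, and choose $\phi_n\in K_{N+n}\cap B_{Y^\ast}$.

By a \emph{function lattice} on a set $\Gamma$, we mean a Banach space $L$ of real functions on $\Gamma$ whose
unit ball is compact for pointwise convergence and solid (if $x\in B_L$ and $|y|\leq |x|$, then $y\in B_L$).

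Finally, we need Rosenthal's lemma (\cite{DU}, Lemma I.4.1): if $(m_k)_k$ is a uniformly bounded sequence of
finitely additive real measures on the subsets of $\N$, and $\delta>0$, there is an infinite set
$A\subseteq\N$ such that $|m_k|(A\setminus\{k\})<\delta$ for every $k\in A$.

\section{Main result.}

\begin{theorem}\label{main}
There exists a non-reflexive Banach space $X$ such that both $X$ and $X^\ast$ are Grothendieck spaces.
Moreover, $\ell_\infty(I;X)$ and $\ell_\infty(I;X^\ast)$ are Grothendieck spaces for every set $I$.
\end{theorem}

Let us first draw a consequence.

\begin{corollary}\label{duals}
Each of the spaces $X, X^\ast, X^{\ast\ast},\ldots$ is a non-reflexive Grothendieck space of finite cotype. In
particular, a dual Grothendieck space may fail property $(V)$.
\end{corollary}

\noindent{\bf Proof.} Let $Y$ be a Banach space. Let $I$ be the set of pairs $(F,n)$, with
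$F\subseteq Y^\ast$ finite and $n\in\N$, directed in the natural way, and take an ultrafilter on $I$ containing
the final segments. By Goldstine's theorem, the weak$^\ast$ limit along this ultrafilter maps the unit ball of
$\ell_\infty(I;Y)$ onto $B_{Y^{\ast\ast}}$. Hence $\ell_\infty(I';Y^{\ast\ast})$ is a quotient of
$\ell_\infty(I'\times I;Y)$. By induction, if $Y$ is any of the spaces $X,X^\ast,X^{\ast\ast},\ldots$, all the
$\ell_\infty$-sums of copies of $Y$ are Grothendieck spaces.

If such a $Y$ had no finite cotype, it would contain the spaces $\ell_\infty^n$ uniformly, by the
Maurey-Pisier theorem (\cite{MP}). Then $\ell_\infty(\N;Y^\ast)$ would map onto
$(\bigoplus_n \ell_1^n)_\infty$, and hence, taking coordinatewise limits along a free ultrafilter, onto
$\ell_1$. This is impossible. Finally, the identity of $Y$ is not weakly compact and fixes no copy of
$c_0$.\hfill$\square$
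\medskip

We now describe the lattices in which humps can be summed. In the examples, an element $r$ of ${\cal R}$ will
be a function of the unit ball, together with auxiliary data witnessing that its norm is at most $1$.

\begin{definition}\label{trunc}
Let $C\geq 1$. A function lattice $L$ on $\Gamma$ has the \emph{$C$-truncation property} if there are a convex
set ${\cal R}$, an affine map $r\mapsto x_r$ from ${\cal R}$ onto $B_L$ and, for each $\gamma\in\Gamma$, a map
$P_\gamma$ from ${\cal R}$ into a Hilbert space, such that, with
$D_\gamma(r,r')=\|P_\gamma(r)-P_\gamma(r')\|$:
\begin{itemize}
\item[{\rm (T1)}] $\sup_{\gamma,r}\|P_\gamma(r)\|<\infty$ and, for $r,r'\in{\cal R}$ and
$0\leq\theta\leq 1$:
\begin{displaymath}
\big\|P_\gamma\big(\theta r+(1-\theta)r'\big)\big\|\leq \|\theta P_\gamma(r)+(1-\theta)P_\gamma(r')\|\,;
\end{displaymath}
\item[{\rm (T2)}] $\big\|(x_r-x_{r'})\,\ind_{\{\gamma\,;\ D_\gamma(r,r')\leq 1\}}\big\|\leq 1/8$ for
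$r,r'\in{\cal R}$;
\item[{\rm (T3)}] $\big\|\max_{n\leq N}|x_{r_n}|\,\ind_{G_n}\big\|\leq C$ for all
$r_1,\ldots,r_N\in{\cal R}$, where:
\begin{equation}\label{Gn}
G_n=\Big\{\gamma\in\Gamma\,;\ \sum_{l=1}^{n-2}D_\gamma(r_l,r_{l+1})\leq 1\Big\}.
\end{equation}
\end{itemize}
\end{definition}

The sets $G_n$ decrease, $G_1=G_2=\Gamma$, and $G_n$ depends only on $r_1,\ldots,r_{n-1}$. Given finitely many
lattices with the $C$-truncation property, any $\ell_\infty$-sum of copies of them has it too: take the disjoint
union of the sets $\Gamma$ and the product of the sets ${\cal R}$, and let $P_\gamma$ act on the factor to
which $\gamma$ belongs.

\begin{lemma}\label{humps}
Let $L$ have the $C$-truncation property. Let $(\phi_n)_n$ be a sequence in $B_{L^\ast}$, and assume that some
$\xi\in B_{L^{\ast\ast}}$ satisfies $\xi(\phi_n)\geq 1/2$ for every $n$. Then there is $z\in B_L$ such that:
\begin{displaymath}
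\limsup_{n\to\infty}|\phi_n(z)|\geq\frac{1}{16\,C}\,\cdot
\end{displaymath}
\end{lemma}

This lemma will take care of $X^\ast$. The next statement will take care of $X$; its point is that the same
constant $C$ occurs in (A) and in (B).

\begin{proposition}\label{pair}
There exist $C\geq 1$, a Banach space $V$ and a separable closed subspace $S$ of $V$ such that:
\begin{itemize}
\item[{\rm (A)}] the annihilator $S^\perp\subseteq V^\ast$ is isometric to a non-reflexive function lattice
with the $C$-truncation property;
\item[{\rm (B)}] if $Y$ is a Banach space and every operator $S\to Y$ of norm $\leq 1$ has an extension
$V\to Y$ of norm $\leq 64\,C$, then $Y$ is a Grothendieck space.
\end{itemize}
\end{proposition}

We postpone the proofs of these two statements.
\medskip

\noindent{\bf Proof of Theorem~\ref{main}.} Take $C$, $V$ and $S$ from Proposition~\ref{pair}, and put
$\eta=1/(64\,C)$. For a Banach space $Y$, let ${\cal U}(Y)$ be the set of operators $u\colon S\to Y$ of norm
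$\leq 1$. Let $Y^+$ be the quotient of $Y\oplus_1\ell_1\big({\cal U}(Y);V\big)$ by the closed linear span of
the vectors $(\eta\,us,-\iota_u s)$, $s\in S$, $u\in{\cal U}(Y)$, where $\iota_u$ is the embedding of the
$u$-th copy of $V$. A functional on $Y^+$ is a bounded family $\big(y^\ast,(v_u^\ast)_u\big)$ such that:
\begin{equation}\label{dual+}
v_u^\ast|_S=\eta\,u^\ast y^\ast,\qquad \forall u\in{\cal U}(Y),
\end{equation}
and its norm is $\max\big(\|y^\ast\|,\sup_u\|v_u^\ast\|\big)$. By the Hahn-Banach theorem, every $y^\ast$
occurs in such a family of norm $\|y^\ast\|$; so $Y$ is isometrically a subspace of $Y^+$. The map $\iota_u$
induces an operator $j_u\colon V\to Y^+$ with $\|j_u\|\leq 1$ and $j_u|_S=\eta\,u$.

Put $X_0=\{0\}$ and $X_{\alpha+1}=X_\alpha^+$; at a limit ordinal, take the completion of the union of the
preceding spaces. Then:
\begin{displaymath}
X=\bigcup_{\alpha<\omega_1}X_\alpha
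\end{displaymath}
is a Banach space, since each sequence in $X$ lies in some $X_\alpha$. It contains $X_1=V/S$, whose dual is
$S^\perp$; hence it is not reflexive.

As $S$ is separable, an operator $u\colon S\to X$ of norm $\leq 1$ takes its values in some $X_\alpha$, and
$\eta^{-1}j_u$ is an extension of $u$ of norm $\leq 64\,C$. Extending coordinate by coordinate, we see that
$\ell_\infty(I;X)$ has the same extension property. By (B), it is a Grothendieck space.
\smallskip

We turn to the dual. Let ${\cal U}$ be the disjoint union of the sets ${\cal U}(X_\alpha)$,
$\alpha<\omega_1$. For $x^\ast\in X^\ast$, a transfinite induction gives
$\|x^\ast|_{X_\alpha}\|\leq\sup_{u\in{\cal U}}\|j_u^\ast x^\ast\|$ for every $\alpha$. Thus
$x^\ast\mapsto(j_u^\ast x^\ast)_u$ is an isometry from $X^\ast$ onto a subspace $E$ of
$F=\ell_\infty({\cal U};V^\ast)$. Put $L=\ell_\infty({\cal U};S^\perp)\subseteq F$. We claim that:
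\begin{itemize}
\item[(i)] each $e\in B_E$ is at distance $\leq 2\eta$ from some element of $B_L$;
\item[(ii)] each $z\in B_L$ is at distance $\leq 2\eta$ from some element of $E$.
\end{itemize}

For (i), note that, by \eqref{dual+}, the restriction to $S$ of each coordinate of $e$ has norm $\leq\eta$.
Subtracting norm-preserving extensions of these restrictions, we get $z\in L$ with $\|e-z\|\leq\eta$, and
$z/(1+\eta)$ is suitable.

For (ii), let $z=(z_u)_u\in B_L$. We define a functional $x^\ast$ of norm $\leq 2$ on the spaces $X_\alpha$
successively. Suppose that it is defined on $X_\alpha$. For $u\in{\cal U}(X_\alpha)$, extend
$\eta\,u^\ast x^\ast$ to a functional $w_u\in V^\ast$ of norm $\leq 2\eta$. The functionals
$v_u^\ast=z_u+w_u$ satisfy \eqref{dual+} and have norm $\leq 1+2\eta\leq 2$, so they define an extension of
$x^\ast$ to $X_{\alpha+1}$, of norm $\leq 2$. At limit ordinals, we extend by continuity. In the end,
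$\|j_u^\ast x^\ast-z_u\|\leq 2\eta$ for all $u\in{\cal U}$, which is (ii).
\smallskip

Assertions (i) and (ii) remain true if we replace $E$, $F$ and $L$ by $\ell_\infty(I;E)$, $\ell_\infty(I;F)$
and $\ell_\infty(I;L)$. We do so, without changing the notation. By (A), $L$ has the $C$-truncation property.

Suppose that $E$ is not a Grothendieck space. Take $(\phi_n)_n$ and $\xi$ as in~\ref{normal}, and extend each
$\phi_n$ to an element of $B_{F^\ast}$. Let $(e_\beta)_\beta$ be a net in $B_E$ converging weak$^\ast$ to
$\xi$. Using (i), choose $z_\beta\in B_L$ with $\|e_\beta-z_\beta\|\leq 2\eta$, and let
$\xi_0\in B_{L^{\ast\ast}}$ be a weak$^\ast$ cluster point of $(z_\beta)_\beta$. Then
$\xi_0(\phi_n|_L)\geq 3/4-2\eta\geq 1/2$ for every $n$, and Lemma~\ref{humps} provides $z\in B_L$ such that:
\begin{displaymath}
\limsup_{n\to\infty}|\phi_n(z)|\geq\frac{1}{16\,C}=4\eta.
\end{displaymath}
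But $(\phi_n)_n$ tends to $0$ at each point of $E$, so this upper limit is $\leq 2\eta$, by (ii). This
contradiction proves the theorem.\hfill$\square$
\bigskip

\noindent{\bf Proof of Proposition~\ref{pair}.} For an integer $M\geq 1$, put:
\begin{displaymath}
m=2^M,\qquad C=18\,M^2,\qquad \Lambda=64\,C,\qquad \eps=\frac{1}{16\,\Lambda}\,\cdot
\end{displaymath}
We fix $M$ so large ($M=128$ will do) that:
\begin{equation}\label{choice}
\sqrt m\geq 64\,\Lambda^2.
\end{equation}
We shall take $S=S_1\oplus_1S_2$ and $V=V_1\oplus_1V_2$. Starting from a sequence as in~\ref{normal}, the first
pair will produce a Hilbertian sequence of vectors on which it is not small. The second pair will then produce
a single vector at which it does not tend to $0$.

Both pairs are defined through their dual balls, in the following way. Let $S_0$ be a Banach space and $\Gamma$
a set. Let ${\cal B}\subseteq B_{S_0^\ast}\times[-1,1]^\Gamma$ be convex, symmetric, and compact for the product
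of the weak$^\ast$ and pointwise topologies, and assume that ${\cal B}$ projects \emph{onto} $B_{S_0^\ast}$.
Then $S_0$ embeds isometrically in $C({\cal B})$, each $s$ being identified with the function
$(a,f)\mapsto a(s)$. Let $V_0$ be the closed subspace of $C({\cal B})$ generated by $S_0$ and the functions
$e_\gamma\colon(a,f)\mapsto f(\gamma)$, $\gamma\in\Gamma$. By the bipolar theorem, $B_{V_0^\ast}$ consists
exactly of the evaluations at the points of ${\cal B}$, and we identify it with ${\cal B}$. In particular, the
unit ball of $S_0^\perp$ is $\{x\,;\ (0,x)\in{\cal B}\}$.

We shall also use the following fact: if $v_1,\ldots,v_N$ are in the unit ball of an $L^2$-space, then:
\begin{equation}\label{three}
\sum_{l=1}^{N-2}\|v_{l+1}-v_l\|_2\leq 1\quad\Longrightarrow\quad
\Big\|\max_{n\leq N}|v_n|\Big\|_2\leq 3,
\end{equation}
because $\max_{n\leq N}|v_n|\leq|v_1|+\sum_{l\leq N-2}|v_{l+1}-v_l|+|v_N|$.
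\medskip

\noindent\emph{Step 1: the first pair.} Let $S_1=\ell_1$. Choose integers $\rho_k\geq 2^{k+4}\eps^{-4}$ and
disjoint intervals $I_k\subseteq\N$ with $|I_k|=2^{\rho_k}$, $k\geq 1$. For each dyadic subinterval $J$ of $I_k$
with $|J|\geq 2$, whose left and right halves are $J^-$ and $J^+$, put:
\begin{displaymath}
d_J=\frac{1}{|J|}\,(\ind_{J^+}-\ind_{J^-})\in B_{\ell_1}.
\end{displaymath}
Let $\Omega_k$ be the finite set of these vectors, with the probability giving $d_J$ the mass
$|J|/(\rho_k|I_k|)$. As the vectors $|J|^{1/2}d_J$ are orthonormal in $\ell_2(I_k)$, Bessel's inequality gives:
\begin{equation}\label{bessel}
\|d\mapsto a(d)\|_{L^2(\Omega_k)}^2\leq 1/\rho_k,\qquad\forall a\in B_{\ell_\infty}.
\end{equation}
We equip $\Omega=\prod_k\Omega_k$ and $\Omega_{<k}=\prod_{l<k}\Omega_l$ with the product probabilities, and we
denote by $\omega_{<k}$ the projection of $\omega\in\Omega$ on $\Omega_{<k}$.

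Let $\Gamma_1=\N\times\Omega$, and let ${\cal B}_1$ be the set of
$(a,f)\in B_{\ell_\infty}\times[-1,1]^{\Gamma_1}$ for which there are non-negative functions $q_{k,d}$ in the
unit ball of $L^2(\Omega_{<k})$ ($k\geq 1$, $d\in\Omega_k$) such that, for all $k$ and $\omega$:
\begin{equation}\label{B1}
\sum_{l\geq 1}f(l,\omega)^2\leq 1\qquad\text{and}\qquad
|f(k,\omega)-a(\omega_k)|\leq\eps\,q_{k,\omega_k}(\omega_{<k}).
\end{equation}
The triples $(a,f,q)$ satisfying these conditions form a compact convex set. Hence ${\cal B}_1$ is compact and
convex, and it is clearly symmetric.

Let $a\in B_{\ell_\infty}$. Say that $k$ is a \emph{hit} for $\omega$ if $|a(\omega_k)|>\eps/2$. By
\eqref{bessel}, the probability that there is at least one hit is at most
$\sum_k4/(\eps^2\rho_k)\leq\eps^2/4$. Put $f(k,\omega)=a(\omega_k)$ if $k$ is the first hit, and
$f(k,\omega)=0$ otherwise. Then \eqref{B1} holds with:
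\begin{displaymath}
q_{k,d}=\frac12+\frac1\eps\,\ind_{\{\text{there is a hit before }k\}},
\end{displaymath}
whose $L^2$-norm is $\leq 1$. So ${\cal B}_1$ projects onto $B_{\ell_\infty}$, and defines a space
$V_1\supseteq S_1$.
\medskip

\noindent\emph{Step 2: $S_1^\perp$ has the $3$-truncation property.} This space is a function lattice on
$\Gamma_1$. Let ${\cal R}$ be the convex set of the pairs $r=(x,q)$ such that $q$ witnesses that
$(0,x)\in{\cal B}_1$. Put $x_r=x$ and:
\begin{displaymath}
P_{(k,\omega)}(r)=\Big(\frac8\eps\,x(\,\cdot\,,\omega),\ q_{k,\omega_k}\Big)\in
\ell_2\oplus_2L^2(\Omega_{<k}).
\end{displaymath}
These maps are affine and uniformly bounded, whence (T1). The function $y$ occurring in (T2) satisfies
$\|y(\,\cdot\,,\omega)\|_2\leq\eps/8$ for each $\omega$; so $(0,8y)\in{\cal B}_1$, with the witnesses
$q_{k,d}=1$.

For (T3), let $r_n=(x^n,q^n)$, $n\leq N$, and $w=\max_n|x^n|\ind_{G_n}$. Fix $\omega$, and let $n(\omega)$ be
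the largest $n\leq N$ such that $G_n$ contains some point $(k,\omega)$. Then
$w(\,\cdot\,,\omega)\leq\max_{n\leq n(\omega)}|x^n(\,\cdot\,,\omega)|$, whose $\ell_2$-norm is $\leq 3$, by
\eqref{three}. Fix now $k$ and $d\in\Omega_k$, and let $n(k,d)$ be the largest $n\leq N$ such that $G_n$
contains some point $(k,\omega)$ with $\omega_k=d$. By \eqref{three} again,
$\tilde q_{k,d}=\max_{n\leq n(k,d)}q^n_{k,d}$ has norm $\leq 3$. Since
$w(k,\omega)\leq\eps\,\tilde q_{k,\omega_k}(\omega_{<k})$, we get $\|w\|\leq 3$.
\medskip

\noindent\emph{Step 3: the second pair.} Let $\Z_m=\Z/m\Z$. Let ${\cal T}$ be the set of finite words
(including the empty one), and $\Sigma$ the set of infinite words, whose letters are the pairs
$(g,p)\in\Z_m\times\N$. The length of $t\in{\cal T}$ is $|t|$, and $\sigma|k$ is the word made of the first $k$
letters of $\sigma\in\Sigma$. Put:
\begin{displaymath}
{\cal N}={\cal T}\times\Z_m,\qquad S_2=\ell_2({\cal N}),\qquad\Gamma_2=\Z_m\times\Sigma.
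\end{displaymath}
For $i\in\Z_m$, $\sigma=\big((g_1,p_1),(g_2,p_2),\ldots\big)\in\Sigma$ and $k\geq 0$, we set:
\begin{displaymath}
\nu_k(i,\sigma)=(\sigma|k,\ g_{k+1}-i)\in{\cal N}.
\end{displaymath}
This depends only on $i$ and $\sigma|(k+1)$; and, for fixed $\sigma$, the map $(k,i)\mapsto\nu_k(i,\sigma)$ is
one-to-one. Let $H$ be the Hilbert space of the families $h=(h_t)_{|t|\geq 1}$ such that
$\|h\|_H^2=\sum_t2^{-|t|}h_t^2<\infty$.

Let ${\cal B}_2$ be the set of $(a,f)\in B_{\ell_2({\cal N})}\times[-1,1]^{\Gamma_2}$ for which there are
$h\in B_H$, with $0\leq h_t\leq 1$, and non-negative vectors $q_t$ in the unit ball of $\ell_1(\Z_m)$
($t\in{\cal T}$) such that:
\begin{equation}\label{B2}
\Big|f(i,\sigma)-\frac{a_{\nu_k(i,\sigma)}}{2\sqrt m}\Big|\leq q_{\sigma|k}(i)+h_{\sigma|(k+1)},
\qquad\forall(i,\sigma)\in\Gamma_2,\ \forall k\geq 0.
\end{equation}
As in Step~1, ${\cal B}_2$ is convex, symmetric and compact.

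Let $a\in B_{\ell_2({\cal N})}$. Put $b_\nu=a_\nu/(2\sqrt m)$ if $|a_\nu|>1/\sqrt m$, and $b_\nu=0$ otherwise.
Then $|b_\nu|\leq a_\nu^2/2$, so that:
\begin{displaymath}
\sum_\nu|b_\nu|\leq\frac12\,,\qquad\text{while}\qquad
\Big|b_\nu-\frac{a_\nu}{2\sqrt m}\Big|\leq\frac{1}{2m}\,\cdot
\end{displaymath}
Define:
\begin{displaymath}
f(i,\sigma)=\sum_{l\geq 0}b_{\nu_l(i,\sigma)},\qquad
q_{\sigma|k}(i)=\frac{1}{2m}+\sum_{l<k}|b_{\nu_l(i,\sigma)}|,
\end{displaymath}
and let $h_t$ be the sum of the $|b_{(s,j)}|$ over all $j\in\Z_m$ and all the words $s$ which begin with $t$.
Splitting the series defining $f$ into $l<k$, $l=k$ and $l>k$, we obtain \eqref{B2}. Moreover $|f|\leq 1/2$,
$\|q_t\|_1\leq 1$, and $\sum_{|t|=k}h_t\leq 1/2$ for each $k$, so that $\|h\|_H\leq 1$. Hence ${\cal B}_2$
projects onto $B_{\ell_2({\cal N})}$, and defines a space $V_2\supseteq S_2$.
\medskip

\noindent\emph{Step 4: $S_2^\perp$ has the $C$-truncation property.} This space is a function lattice on
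$\Gamma_2$. Taking $q_t(i)=1/m$ and $h=0$, we see that:
\begin{equation}\label{equiv}
\|x\|_\infty\leq\|x\|\leq m\,\|x\|_\infty\,;
\end{equation}
so it is isomorphic to $\ell_\infty(\Gamma_2)$, and is not reflexive.

Let ${\cal R}$ be the convex set of the triples $r=(x,q,h)$ such that $(q,h)$ witnesses that
$(0,x)\in{\cal B}_2$, and put $x_r=x$. For $\sigma\in\Sigma$, define $Q_\sigma=Q_\sigma^r\in[0,1]^{\Z_m}$ by:
\begin{equation}\label{Q}
Q_\sigma(i)=\sup\Big\{\big(|x(i,\tau)|-2h_{\tau|(k+1)}-2h_{\sigma|(k+1)}\big)^+\,;\ k\geq 0,\
\tau|k=\sigma|k\Big\}.
\end{equation}
Each $Q_\sigma(i)$ is a non-negative convex function of $r$. We first show that:
\begin{equation}\label{light}
\|Q_\sigma\|_1\leq M+2.
\end{equation}
Split $[0,1]$ into the $M+1$ \emph{classes} $[0,1/m]$ and $(2^{l-1}/m,2^l/m]$, $1\leq l\leq M$. If $\alpha$ and
$\alpha'$ are in the same class, then $\alpha'\leq 2\alpha+1/m$. For each class $c$ which contains one of the
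numbers $h_{\sigma|(k+1)}$, let $k_c$ be the least $k\geq 0$ such that $h_{\sigma|(k+1)}\in c$. Take $k$ and
$\tau$ as in \eqref{Q}, and let $c$ be the class of $h_{\sigma|(k+1)}$. Since $\tau|k_c=\sigma|k_c$, we have,
by \eqref{B2}:
\begin{displaymath}
|x(i,\tau)|\leq q_{\sigma|k_c}(i)+h_{\tau|(k_c+1)}.
\end{displaymath}
If $k=k_c$, the last term is $h_{\tau|(k+1)}$. If $k>k_c$, it equals $h_{\sigma|(k_c+1)}$, which is
$\leq 2h_{\sigma|(k+1)}+1/m$. Therefore $Q_\sigma(i)\leq\sum_cq_{\sigma|k_c}(i)+1/m$, and \eqref{light}
follows.

Now put:
\begin{displaymath}
P_{(i,\sigma)}(r)=\big(8m\,x(i,\sigma),\ h,\ m\,Q_\sigma^r\big)\in\R\oplus_2H\oplus_2\ell_2(\Z_m).
\end{displaymath}
These maps are uniformly bounded; their first two components are affine, and the third one has non-negative
convex coordinates. This gives (T1), and (T2) follows from \eqref{equiv}.

For (T3), let $r_n=(x^n,q^n,h^n)$, $n\leq N$, and write $Q^n_\sigma$ for $Q_\sigma^{r_n}$ and
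$w=\max_n|x^n|\ind_{G_n}$. Let $n(\sigma)$ be the largest $n\leq N$ such that $G_n$ contains some point
$(i,\sigma)$, and let $n^\ast=\max_\sigma n(\sigma)$. Put:
\begin{displaymath}
\tilde h=\max_{n\leq n^\ast}h^n,\qquad U_\sigma=\max_{n\leq n(\sigma)}Q^n_\sigma.
\end{displaymath}
We have $0\leq\tilde h_t\leq 1$, and $\|\tilde h\|_H\leq 3$ by \eqref{three}. If $n<n(\sigma)$, the definition
of $G_{n(\sigma)}$ gives $\|Q^n_\sigma-Q^1_\sigma\|_2\leq 1/m$. Hence
$U_\sigma\leq Q^1_\sigma+1/m+Q_\sigma^{n(\sigma)}$ and, by \eqref{light}:
\begin{displaymath}
\|U_\sigma\|_1\leq 2M+5.
\end{displaymath}

Fix $t\in{\cal T}$, of length $k$. For each class $c$, consider the words $\sigma\in\Sigma$ such that
$\sigma|k=t$ and $\tilde h_{\sigma|(k+1)}\in c$. If there are any, choose one, $\sigma_c$, for which
$n(\sigma)$ is largest. Put:
\begin{displaymath}
\tilde q_t=\frac2m+\sum_cU_{\sigma_c},\qquad\text{so that}\qquad
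\|\tilde q_t\|_1\leq 2+(M+1)(2M+5)\leq C.
\end{displaymath}
Let $\tau\in\Sigma$ with $\tau|k=t$, and let $c$ be the class of $\tilde h_{\tau|(k+1)}$. If
$(i,\tau)\in G_n$, then $n\leq n(\tau)\leq n(\sigma_c)\leq n^\ast$, and \eqref{Q} gives:
\begin{align*}
|x^n(i,\tau)|&\leq Q^n_{\sigma_c}(i)+2h^n_{\tau|(k+1)}+2h^n_{\sigma_c|(k+1)}\\
&\leq U_{\sigma_c}(i)+2\tilde h_{\tau|(k+1)}+2\Big(2\tilde h_{\tau|(k+1)}+\frac1m\Big)
\leq\tilde q_t(i)+6\,\tilde h_{\tau|(k+1)}.
\end{align*}
Since $C\geq 18$, the pair $(\tilde q/C,6\tilde h/C)$ witnesses that $(0,w/C)\in{\cal B}_2$. This proves (T3).
\smallskip

As $S^\perp=S_1^\perp\oplus_\infty S_2^\perp$, assertion (A) follows from Steps~2 and~4.
\medskip

\noindent\emph{Step 5: a Hilbertian sequence.} Let $Y$ be as in (B). Then every contraction from $S_1$
(resp.\ $S_2$) into $Y$ has an extension to $V_1$ (resp.\ $V_2$) of norm $\leq\Lambda$. Suppose that $Y$ is not
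a Grothendieck space, and take $(\phi_n)_n$ as in~\ref{normal}. Using in turn Goldstine's theorem and the
weak$^\ast$ convergence to $0$, we find a subsequence, still denoted by $(\phi_n)_n$, and vectors $y_j\in B_Y$
such that:
\begin{displaymath}
\phi_n(y_j)>5/8\quad\text{if }n\leq j,\qquad|\phi_n(y_j)|<1/8\quad\text{if }n>j.
\end{displaymath}
Let $u\colon\ell_1\to Y$ map the $j$-th basis vector to $y_j$. There is a contraction $T_1\colon V_1\to Y$
which extends $u/\Lambda$. For $d=d_J\in\Omega_k$, put $n(d)=\min J^+\in I_k$. Then:
\begin{displaymath}
\phi_{n(d)}(T_1d)\geq\frac{1}{2\Lambda}\Big(\frac58-\frac18\Big)=4\eps.
\end{displaymath}
Thus $T_1^\ast\phi_{n(d)}$ is a point $(a^d,f^d)$ of ${\cal B}_1$ such that $a^d(d)\geq 4\eps$. Choose
witnesses for this point, and denote by $q^d\in L^2(\Omega_{<k})$ the one of index $(k,d)$. Conditioning on
$\omega_k$ and using Chebyshev's inequality, we see that each of the events:
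\begin{displaymath}
A_k=\{\omega\in\Omega\,;\ q^{\omega_k}(\omega_{<k})\leq 2\}
\end{displaymath}
has probability $\geq 3/4$. So some $\omega$ belongs to $A_k$ for infinitely many $k$. For these $k$,
\eqref{B1} gives:
\begin{displaymath}
\phi_{n(\omega_k)}(T_1e_{(k,\omega)})=f^{\omega_k}(k,\omega)\geq 4\eps-2\eps=2\eps.
\end{displaymath}
The indices $n(\omega_k)$ are distinct. Moreover, the first condition in \eqref{B1} shows that
$\|\sum_k\alpha_ke_{(k,\omega)}\|\leq(\sum_k\alpha_k^2)^{1/2}$ for all finite sums.

Let us put these values of $k$ in bijection with the countable set ${\cal N}$, and let $(s_\nu)_\nu$ be the unit
vector basis of $S_2$. We have obtained a contraction $v\colon S_2\to Y$ and a family
$(\psi_\nu)_{\nu\in{\cal N}}$ in $B_{Y^\ast}$ such that:
\begin{equation}\label{hilbert}
\psi_\nu(vs_\nu)\geq 2\eps,\quad\forall\nu\in{\cal N},\qquad\text{and}\qquad
\big(\psi_\nu(y)\big)_\nu\in c_0({\cal N}),\quad\forall y\in Y.
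\end{equation}

\noindent\emph{Step 6: a single vector.} Let $T_2\colon V_2\to Y$ be a contraction extending $v/\Lambda$. Each
$T_2^\ast\psi_\nu$ is a point $(a^\nu,f^\nu)$ of ${\cal B}_2$; let $(q^\nu,h^\nu)$ be witnesses for it. By
\eqref{hilbert} and \eqref{choice}:
\begin{equation}\label{signal}
\frac{a^\nu_\nu}{2\sqrt m}\geq\frac{\eps}{\Lambda\sqrt m}=\frac{1}{16\,\Lambda^2\sqrt m}\geq\frac4m\,\cdot
\end{equation}
An element of $H$ is square-summable over the words of any given length. Hence, for each $t\in{\cal T}$, we can
choose $p(t)\in\N$ such that, $t^\frown(g,p)$ denoting the word $t$ followed by the letter $(g,p)$:
\begin{equation}\label{future}
h^{(t,j)}_{t^\frown(g,p(t))}\leq\frac1m\,,\qquad\forall j,g\in\Z_m.
\end{equation}

Let $i,g_1,g_2,\ldots$ be independent random variables, uniformly distributed on $\Z_m$. Define a random word
$\sigma\in\Sigma$ by taking $\big(g_{k+1},p(\sigma|k)\big)$ as its $(k+1)$-th letter, and write
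$\nu_k=\nu_k(i,\sigma)$. Conditionally on $\sigma|k=t$, the pair $(i,g_{k+1}-i)$ is uniformly distributed on
$\Z_m\times\Z_m$, so the mean of $q^{\nu_k}_{\sigma|k}(i)$ is:
\begin{displaymath}
\frac{1}{m^2}\sum_{j\in\Z_m}\big\|q^{(t,j)}_t\big\|_1\leq\frac1m\,\cdot
\end{displaymath}
Therefore $\P\big(q^{\nu_k}_{\sigma|k}(i)\leq 2/m\big)\geq 1/2$ for every $k$, and we may fix $(i,\sigma)$ so
that $q^{\nu_k}_{\sigma|k}(i)\leq 2/m$ for infinitely many $k$. For these $k$, we get from \eqref{B2},
\eqref{signal} and \eqref{future}:
\begin{displaymath}
\psi_{\nu_k}(T_2e_{(i,\sigma)})=f^{\nu_k}(i,\sigma)\geq\frac4m-\frac2m-\frac1m=\frac1m\,\cdot
\end{displaymath}
As the $\nu_k$ are distinct, this contradicts \eqref{hilbert} for $y=T_2e_{(i,\sigma)}$. Assertion (B) is
proved.\hfill$\square$
\bigskip

\noindent{\bf Proof of Lemma~\ref{humps}.} We follow the pattern of~\cite{LLQR}, Lemma~7. There, smallness in
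measure is part of the hypothesis; here we have first to find a measure, and then a sequence whose increments
are small for it. Suppose that the conclusion fails. Then, in particular:
\begin{equation}\label{small}
\limsup_{n\to\infty}|\phi_n(z)|<1/16,\qquad\forall z\in B_L.
\end{equation}

For $g\in\ell_\infty(\Gamma)$, let $g\phi_n\in L^\ast$ be the functional $x\mapsto\phi_n(gx)$, and put
$\lambda_n(g)=\xi(g\phi_n)$. Each $\lambda_n$ is a finitely additive measure on $\Gamma$, of total variation
$\leq 1$, and $\lambda_n(\Gamma)\geq 1/2$. Let $\mu$ be a weak$^\ast$ cluster point of $(|\lambda_n|)_n$ in
$\ell_\infty(\Gamma)^\ast$. It is positive, and $\mu(\Gamma)\leq 1$.

By Goldstine's theorem, the convex sets:
\begin{equation}\label{slices}
\{r\in{\cal R}\,;\ \phi(x_r)>\alpha\},\qquad\phi\in L^\ast,\quad\alpha<\xi(\phi),
\end{equation}
have the finite intersection property. By Zorn's lemma, they belong to a family ${\cal F}$ of convex subsets of
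${\cal R}$ which is maximal with this property. Such a family is stable under finite intersections, and contains
each convex set which meets all its members.

By (T1), the function $\Phi(r)=\int\|P_\gamma(r)\|^2\,d\mu(\gamma)$ is convex and bounded. Put
$\Phi_0=\sup_{F\in{\cal F}}\inf_F\Phi$, and let $\delta>0$. The convex set $\{\Phi<\Phi_0+\delta\}$ meets all
the members of ${\cal F}$, so it belongs to ${\cal F}$. Hence there is $F\in{\cal F}$ on which
$|\Phi-\Phi_0|<\delta$. For $r,r'\in F$, the parallelogram identity and (T1) give:
\begin{displaymath}
\frac14\int D_\gamma(r,r')^2\,d\mu(\gamma)\leq\frac{\Phi(r)+\Phi(r')}{2}-\Phi\Big(\frac{r+r'}{2}\Big)
\leq 2\delta.
\end{displaymath}
By the Cauchy-Schwarz inequality, we can therefore find $F_1\supseteq F_2\supseteq\cdots$ in ${\cal F}$ such
that:
\begin{equation}\label{cauchy}
\int D_\gamma(r,r')\,d\mu(\gamma)\leq 2^{-l-5},\qquad\forall r,r'\in F_l.
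\end{equation}

We now choose, by induction, elements $r_k\in F_k$ and integers $n_2<n_3<\cdots$. We write $x_k=x_{r_k}$, and
define $G_k$ by \eqref{Gn}. Take any $r_1\in F_1$. Let $k\geq 2$, and suppose that $r_1,\ldots,r_{k-1}$ have
been chosen. The set $G_k$ is then known and, by \eqref{cauchy}:
\begin{displaymath}
\mu(\Gamma\setminus G_k)\leq\sum_{l=1}^{k-2}\int D_\gamma(r_l,r_{l+1})\,d\mu(\gamma)\leq\frac{1}{32}\,\cdot
\end{displaymath}
By the definition of $\mu$ and by \eqref{small}, there is an integer $n_k$, larger than the preceding ones, such
that:
\begin{displaymath}
|\lambda_{n_k}|(\Gamma\setminus G_k)<1/16\qquad\text{and}\qquad|\phi_{n_k}(x_1\ind_{G_k})|<1/16.
\end{displaymath}
The first inequality gives $\xi(\ind_{G_k}\phi_{n_k})=\lambda_{n_k}(G_k)>7/16$. Since the sets \eqref{slices}
belong to ${\cal F}$, we can choose $r_k\in F_k$ such that:
\begin{displaymath}
\phi_{n_k}(x_k\ind_{G_k})>7/16,
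\end{displaymath}
and the induction is complete.

Our humps are the functions:
\begin{displaymath}
z_k=(x_k-x_1)\,\ind_{G_k\setminus G_{k+1}},\qquad k\geq 2.
\end{displaymath}
For $\gamma\in G_{k+1}$, we have $D_\gamma(r_1,r_k)\leq 1$; so $\|(x_k-x_1)\ind_{G_{k+1}}\|\leq 1/8$, by (T2).
It follows that:
\begin{displaymath}
\phi_{n_k}(z_k)>\frac{7}{16}-\frac{1}{16}-\frac18=\frac14\,\cdot
\end{displaymath}
On the other hand, the $z_k$ have disjoint supports, so that
$\sum_k|z_k|\leq|x_1|+\sup_k|x_k|\ind_{G_k}$. Since $B_L$ is closed for pointwise convergence, (T3) shows that
this sum belongs to $L$, and that:
\begin{displaymath}
\Big\|\sum_{k\geq 2}|z_k|\,\Big\|\leq C+1\leq 2C.
\end{displaymath}
Hence the formula $m_k(A)=\phi_{n_k}\big(\sum_{j\in A}z_j\big)$, in which the sum is taken pointwise, defines a
uniformly bounded sequence of finitely additive measures on the subsets of $\{2,3,\ldots\}$. Rosenthal's lemma
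gives an infinite set $A$ such that $|m_k|(A\setminus\{k\})<1/8$ for all $k\in A$. The function
$z=\frac{1}{2C}\sum_{j\in A}z_j$ is in $B_L$, and $\phi_{n_k}(z)\geq 1/(16\,C)$ for every $k\in A$. This
contradicts our assumption, and proves Lemma~\ref{humps}.\hfill$\square$

\section{Comments}

\noindent{\bf Remark 1.} A separable Grothendieck space is reflexive, so $X$ cannot be separable. However,
\emph{there is a separable non-reflexive space $Z$ such that $Z^\ast,Z^{\ast\ast},\ldots$ are all Grothendieck
spaces of finite cotype.} Indeed, every separable subspace of a Banach space $X$ is contained in a separable
subspace $Z$ for which there is a linear norm-preserving extension operator $Z^\ast\to X^\ast$ (\cite{SY}).
Starting with a non-reflexive separable subspace of our space $X$, we get a non-reflexive $Z$ such that $Z^\ast$
is complemented in $X^\ast$. Each dual of $Z$ is then complemented in the corresponding dual of $X$, and
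Corollary~\ref{duals} applies.
\medskip

\noindent{\bf Remark 2.} The ultrapowers of $X$ and of its duals are Grothendieck spaces too, being quotients
of $\ell_\infty$-sums. For complex scalars, Theorem~\ref{main} and Corollary~\ref{duals} follow by
complexification.
\medskip

\noindent{\bf Remark 3.} It would be of no use to know only that $S^\perp$ is a Grothendieck space. The
perturbation which we can afford has size of order $1/C$, and the extension constant of $X$ is its inverse.
Everything thus rests on the comparison \eqref{choice} between the truncation constant of Step~4, of order
$(\log m)^2$, and the gain of order $\sqrt m$ made in Step~6. The constant $m$ of the isomorphism
\eqref{equiv} with $\ell_\infty(\Gamma_2)$ would be too large.
\medskip

\noindent{\bf Remark 4.} Our argument gives no explicit value for the cotypes of $X$ and $X^\ast$. We do not
know whether both can be taken equal to $2$, as in Pisier's space.

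\end{document}
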